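\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\cyl}{cyl}
\DeclareMathOperator{\conf}{conf}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\hor}{hor}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theocite}{Theorem}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

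\begin{document}
\title[Periodic regions and Siegel--Veech constants for orbit closures]{Areas of periodic regions and Siegel--Veech constants for arbitrary orbit closures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bauer and Goujard computed the Siegel--Veech constants that count the cylinders of a configuration, weighted by powers of their area, in strata of Abelian differentials. We extend their formula to every $GL^+(2,\R)$-orbit closure, of any rank and any REL. We find the joint distribution of the areas of the cylinders, and express the constants through volumes of the principal boundary.

We deduce that Vorobets' law for the area of a cylinder characterizes strata. We also show that the intersection formula for the area Siegel--Veech constant conjectured by Chen, M\"oller and Sauvaget fails for an orbit closure in genus three.
\end{abstract}
\maketitle

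\section{Introduction}

\subsection{Some known results}

Let $\cH(\alpha)$ be a stratum of Abelian differentials with labelled zeros of orders $\alpha=(d_1,\dots,d_m)$, all $d_i\ge1$. Its points are translation surfaces. Their closed regular geodesics fill maximal cylinders, and the \emph{width} of a cylinder is the length of these geodesics.

By \cite{EMi,EMM}, each $GL^+(2,\R)$-orbit closure $\cM$ is locally linear in period coordinates and carries a natural invariant measure. Its complex dimension is $d=2\rk+r$, where the \emph{REL} $r$ is the dimension of the space of deformations in $\cM$ that fix the absolute periods. On almost every surface of area one in $\cM$, the number of cylinders of width at most $L$ is asymptotic to $c_{\cyl}\pi L^2$ \cite{Ve,EMa}. Weighting the cylinders by their area, or keeping only those of area at least $x$, gives further \emph{Siegel--Veech constants} $c_{\area}$ and $c_{\cyl,A\ge x}$.

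\begin{theocite}[Vorobets \cite{Vo}]
If $\cM$ is a connected component of a stratum, then $c_{\area}/c_{\cyl}=1/(d-1)$ and $c_{\cyl,A\ge x}/c_{\cyl}=(1-x)^{d-2}$.
\end{theocite}

Eskin, Masur and Zorich \cite{EMZ} sorted the cylinders in a stratum into configurations of homologous saddle connections. Shrinking a configuration $\cC$ leads to its principal boundary stratum $\cH(\alpha')$.

\begin{theocite}[Bauer--Goujard {\cite[Theorem 1]{BG}}]
Let $\cM$ be a connected component of a stratum, let $\cC$ have $q\ge1$ cylinders, and put $n=d-q-1$. For $p\ge0$, the cylinders of $\cC$ weighted by the $p$-th power of their area have Siegel--Veech constant
\[
c_{\area^p}(\cM,\cC)=M\,\frac{\Vol(\cH_1(\alpha'))}{\Vol(\cM_1)}\,
\frac{q\,(n-1)!}{(p+1)\cdots(p+q+n-1)},
\]
where $M$ is the combinatorial constant of \cite{EMZ}.
\end{theocite}

Strata of quadratic differentials were treated by Athreya, Eskin and Zorich \cite{AEZ} in genus zero, and by Goujard \cite{Go} in general. Chen, Goujard and M\"oller \cite{CGM} expressed $c_{\area}$ and $c_{\cyl}$ through boundary volumes for all orbit closures with $r=0$. In that case they also proved the following conjecture of Chen, M\"oller and Sauvaget \cite[Conjecture 4.3]{CMS}:
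\begin{equation}\label{eq:conj}
c_{\area}(\cM)\overset{?}{=}-\frac1{4\pi^2}\,
\frac{\int_{\mathbb P\overline\cM}\xi^{2\rk-2}\psi_1\cdots\psi_r\,\delta}
{\int_{\mathbb P\overline\cM}\xi^{2\rk-1}\psi_1\cdots\psi_r}.
\end{equation}
Here $\mathbb P\overline\cM$ is the normalized closure in the multi-scale compactification, $\xi=c_1(\mathcal O(1))$, $\delta$ is the boundary class, and the $\psi_i$ are the cotangent classes at $r$ of the zeros. The formula holds for strata \cite{CMSZ}. For $r>0$, Chen and Mullane \cite[Problem 3.12]{CMu} ask for the principal boundary, for a recursion computing $c_{\area}$, and for a proof of \eqref{eq:conj}.

\subsection{Statement of results}\label{sec:results}

From now on $\cM$ is an arbitrary orbit closure in $\cH(\alpha)$. Let $T\subset H^1(S,\Sigma;\R)$ be its real tangent space at $S$, where $\Sigma$ is the set of zeros.

A \emph{configuration} on $S$ consists of all the saddle connections and all the cylinders $C_1,\dots,C_k$ in one oriented direction, with $k\ge1$. Its \emph{length} is the smallest width of a $C_i$. We let $w_i\ge1$ be the width of $C_i$ divided by this length. Intersection with the core curve of $C_i$ defines a class $\gamma_i^*\in H^1(S,\Sigma;\R)$. The \emph{twist space} is
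\[
W=\Big\{u\in\R^k:\ \sum u_i\gamma_i^*\in T\Big\},\qquad\text{and we put}\quad q=\dim W,\quad n=d-q-1 .
\]
In a stratum $W=\R^k$. In general the heights of the cylinders satisfy linear relations, and $q$ is the number of independent heights.

Give $W$ the Lebesgue measure for which the lattice $\Lambda=W\cap\bigoplus w_i\Z$ has covolume one. Let $\dd a$ be the image of this measure on the polyhedral cone
\[
K=\{(w_1u_1,\dots,w_ku_k):\ u\in W,\ \text{all }u_i>0\}.
\]
We write $|a|=a_1+\dots+a_k$. The section $K\cap\{|a|=1\}$ carries the measure $\dd_1a$ determined by $\dd a=t^{q-1}\dd t\,\dd_1a$, where $t=|a|$.

The \emph{type} $\cC$ of a configuration records its combinatorics, its ratios of lengths and $W$ (section~\ref{sec:notation}). For a bounded measurable function $F$, count the configurations of type $\cC$ and length at most $L$ with weight $F(a_1,\dots,a_k)$, where $a_i$ is the area of $C_i$. Let $c_F(\cM,\cC)$ be the resulting Siegel--Veech constant, and write $c_{\conf}$ when $F=1$. In sections~\ref{sec:method} and~\ref{sec:boundary} we prove:

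\begin{theorem}\label{th:main}
Let $\cM$ be any orbit closure and $\cC$ an admissible type.

{\rm(a)} Suppose $n\ge1$. The principal boundary of $\cC$ is a finite union of linear subvarieties $\cM'_j$ in strata of possibly disconnected surfaces. They have dimension $n$ and finite volume, and
\[
c_F(\cM,\cC)=\sum_jM_j\frac{\Vol(\cM'_{j,1})}{\Vol(\cM_1)}
\int_{K\cap\{|a|<1\}}F(a)\,(1-|a|)^{n-1}\,\dd a .
\]
The constant $M_j$ is the finite weighted count \eqref{eq:M} of the ways to smooth a generic surface of $\cM_j'$ into $\cM$.

{\rm(b)} Suppose $n=0$. Then the cylinders fill the surface, and
\[
c_F(\cM,\cC)=\frac{M}{\Vol(\cM_1)}\int_{K\cap\{|a|=1\}}F(a)\,\dd_1a .
\]
Here $M=2B/|\Aut\cC|$, and $B$ is the finite number of twist tori of type $\cC$ (section~\ref{sec:method}).
\end{theorem}

Count each cylinder according to its own width, with weight the $p$-th power of its area. We get:

\begin{corollary}\label{cor:p}
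For $p\ge0$ and $n\ge1$,
\[
c_{\area^p}(\cM,\cC)=\sum_jM_j\frac{\Vol(\cM'_{j,1})}{\Vol(\cM_1)}\cdot
\frac{(n-1)!}{\Gamma(d-1+p)}\sum_{i=1}^k\frac1{w_i^2}\int_Ka_i^p\,e^{-|a|}\,\dd a .
\]
For $n=0$, replace $(n-1)!\sum_jM_j\Vol(\cM'_{j,1})$ by $M$.
\end{corollary}

\begin{remark}
(a) In a stratum $K=(0,\infty)^q$ and $w_i=1$. The last sum is then $q\,\Gamma(p+1)$, which gives the formula of Bauer and Goujard.

(b) Taking $p=1$ and summing over $\cC$ expresses $c_{\area}(\cM)$ through boundary volumes for every REL. This answers the part of \cite[Problem 3.12]{CMu} that concerns volumes. If $r=0$ then $q=1$ and $K$ is a ray, which is the case of \cite{CGM}.
\end{remark}

The total area of the periodic region obeys a universal law.

\begin{corollary}\label{cor:beta}
Among the configurations of type $\cC$, the total area $|a|$ has the Beta distribution with parameters $(q,n)$, and equals $1$ if $n=0$. In particular
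\[
\frac{c_{|a|^p}(\cM,\cC)}{c_{\conf}(\cM,\cC)}=\frac{\Gamma(q+p)\,\Gamma(d-1)}{\Gamma(q)\,\Gamma(d-1+p)} .
\]
The vector $a/|a|$ is independent of $|a|$ and uniformly distributed on the polytope $K\cap\{|a|=1\}$.
\end{corollary}

Since no orbit closure is excluded, the equidistribution theorems of \cite{EMM,Fo} carry these formulas over to every surface. Let $N_\varphi(S,L)$ be the sum of $\varphi(\area C)$ over the oriented cylinders $C$ of $S$ of width at most $L$.

\begin{corollary}\label{cor:every}
Let $S$ be any surface of area one, with orbit closure $\cM$. There is a set $Z\subset\R_+$ of density zero such that, for every continuous $\varphi$ on $[0,1]$,
\[
\lim_{t\to\infty,\ t\notin Z}\frac{N_\varphi(S,e^t)}{\pi e^{2t}}
=\sum_\cC\sum_{i}w_i^{-2}\,c_{\varphi(a_i)}(\cM,\cC).
\]
\end{corollary}

In section~\ref{sec:extremal} we turn to extremal properties. In a stratum the mean area of the periodic region is at most $1/3$ \cite{BG}. The general bound is as follows.

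\begin{theorem}\label{th:max}
The mean area of the periodic region of type $\cC$ satisfies
\[
\frac{c_{|a|}(\cM,\cC)}{c_{\conf}(\cM,\cC)}=\frac q{d-1}\le\frac{r+1}{2\rk+r-1}.
\]
For every $\rk\ge1$ and $r\ge0$, equality holds for some $\cM$ and $\cC$.
\end{theorem}

A cylinder $C_i$ is \emph{free} if $\gamma_i^*\in T$. Let $\theta(\cM)$ be the Siegel--Veech constant of the free cylinders divided by $c_{\cyl}(\cM)$. The next result is a converse to Vorobets' theorem.

\begin{theorem}\label{th:converse}
There is $x_0=x_0(\cM)<1$ such that
\[
\frac{c_{\cyl,A\ge x}(\cM)}{c_{\cyl}(\cM)}=\theta(\cM)\,(1-x)^{d-2}\qquad\text{for }x_0<x<1 .
\]
Moreover $\theta(\cM)=1$ if and only if $\cM$ is a connected component of a stratum.
\end{theorem}

Finally, in section~\ref{sec:counter} we show that \eqref{eq:conj} does not extend to positive REL. In this statement cylinders are unoriented, as in \cite{EKZ,CGM}.

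\begin{theorem}\label{th:counter}
There is an orbit closure in $\cH(1,1,1,1)$ with $\rk=r=1$ and $c_{\area}=9/(2\pi^2)$, for which the right hand side of \eqref{eq:conj} is at least $39/(8\pi^2)$. This holds whichever of the four zeros carries the class $\psi_1$.
\end{theorem}

\begin{remark}
Two questions are left open. We do not remove the set $Z$ from Corollary~\ref{cor:every}; for $\varphi=1$ this is the counting conjecture of \cite{EMM}. Nor do we offer a corrected form of \eqref{eq:conj}.
\end{remark}

The idea of separating the cylinders from the rest of the surface comes from \cite{Vo,EMZ,BG}. Wright's cylinder deformation theorem \cite{Wr} makes it available in any orbit closure. The surgery in section~\ref{sec:boundary} is a variant of those of \cite{EMZ}, and we control it by theorems of Chen--Wright \cite{CW} and Dozier \cite{Do}. The results we quote are stated as (T1)--(T6) in section~\ref{sec:toolbox}.

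\subsection{Notation}\label{sec:notation}

We replace $\cM$ by its normalization, so that each point has one tangent space $T$. Measures are understood in the orbifold sense. Write the periods as $x+iy$ with $x,y\in T$. A flat volume element on $T$ gives the measure $\dd\mu=\dd x\,\dd y$ on $\cM$. As in \cite{EMZ,BG}, $\cM_1$ is the locus of area one and $\Vol(\cM_1)=2d\,\mu(\area\le1)$. The same convention applies to the $\cM'_j$, with $n$ in place of $d$.

Rotate a configuration so that it points to the right. Its saddle connections form a ribbon graph $G$. Let $\gamma$ be the core curve of a cylinder of smallest width. Let $s_i$ be a saddle connection crossing $C_i$ upwards, so that $\gamma_i^*(s_j)=\delta_{ij}$. Let $h=(h_1,\dots,h_k)$ be the vector of heights. We put
\[
E=\{\tau\in T:\tau(\gamma)=0\},\qquad W_+=W\cap(0,\infty)^k,
\]
and identify $u\in W$ with $\sum u_i\gamma_i^*\in T$.

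The \emph{type} $\cC$ consists of the following data:
\begin{itemize}
\item the oriented ribbon graph $G$, with its labelled vertices and its angles;
\item the length $\ell_e$ of each edge $e$, divided by the length of the configuration;
\item the pairs of boundary circles of $G$ that bound the cylinders;
\item the twist space $W$.
\end{itemize}
Its finite symmetry group is $\Aut\cC$. A \emph{naming} of a configuration is an identification with these data. If $F$ is not symmetric, we average it over the namings.

A configuration is \emph{regular} if
\begin{enumerate}
\item[(i)] each edge of $G$ is a multiple of $\gamma$ as a linear form on $T$;
\item[(ii)] $(\tau(s_1),\dots,\tau(s_k))\in W$ for all $\tau\in E$.
\end{enumerate}
A type is \emph{admissible} if it is the type of a regular configuration on a set of positive measure. There are countably many admissible types, since there are countably many charts and homology classes.

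Bounded weights on configurations or on cylinders satisfy the hypotheses of \cite{EMa}. So the constant $c_F$ exists, and for integrable $f\ge0$ on $\R^2$
\begin{equation}\label{eq:SV}
\frac1{\Vol(\cM_1)}\int_{\cM_1}\ \sum_{\text{type }\cC}F(a)\,f(\hol\gamma)=c_F(\cM,\cC)\int_{\R^2}f .
\end{equation}

\section{Siegel--Veech constants}

\subsection{General method}\label{sec:method}

\begin{lemma}\label{lem:regular}
On almost every surface of $\cM$, all configurations are regular.
\end{lemma}

\begin{proof}
Work in a chart. Suppose two homology classes $\beta,\beta'$ are not proportional on $T$. They have parallel holonomies only where $\beta(x)\beta'(y)=\beta'(x)\beta(y)$, which is a null set. There are countably many such pairs, so (i) holds almost everywhere.

When (i) holds, the $C_i$ form one class of $\cM$-parallel cylinders, so $h\in W$ by (T1). Once the configuration is horizontal we have $y\in E$ and $h=(y(s_i))_i$. If (ii) fails, the condition $h\in W$ therefore confines $y$ to a proper subspace of $E$. This again gives a null set, for each of the countably many choices of classes.
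\end{proof}

Fix an admissible type $\cC$. Let $V\subset H_1(S,\Sigma;\R)$ be spanned by the edges of $G$ and the $s_i$, and put $T'=T\cap\Ann V$. By (i) and (ii),
\begin{equation}\label{eq:split}
T=\R\eta\oplus W\oplus T',\qquad E=W\oplus T',\qquad\dim T'=n,
\end{equation}
where $\eta\in T$ is any vector with $\eta(\gamma)=1$. The volume elements of $T$ and $W$ induce one on $T'$, independent of $\eta$.

Let $\Theta$ be the union of $G$ and the cylinders. Let $Y$ be the metric completion of $S\setminus\Theta$, and let $A_0$ be its area. If $Y$ is empty, then $V=H_1(S,\Sigma;\R)$ and $n=0$. Otherwise $Y$ contains a non-horizontal saddle connection. The vector $y-h\in T'$ does not vanish on it, so $n\ge1$.

Let $\cS_\eps$ be the set of surfaces of $\cM$ with a named regular horizontal configuration of type $\cC$ and length $\eps$. Adding $u\in W\otimes\C$ to the periods shears and stretches the cylinders, and leaves $G$ and $Y$ unchanged. As $\cM$ is closed, the surface stays in $\cS_\eps$ as long as its heights stay in $W_+$. Fix $h^0\in W_+$ and put
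\[
\cR_\eps=\{S\in\cS_\eps:\ h=\eps h^0\}.
\]
Vertical stretching of the cylinders identifies $\cS_\eps$ with $W_+\times\cR_\eps$. The periods on $\cR_\eps$ are locally
\begin{equation}\label{eq:coord}
z=z'+\eps(\eta+u+ih^0),\qquad z'\in T'\otimes\C,\quad u\in W .
\end{equation}
We give $\cR_\eps$ the measure $\dd\nu_\eps=\dd u\,\dd z'$. The torus $W/\Lambda$ acts freely on $\cR_\eps$ by twisting. We call its orbits \emph{twist tori}; each has $\dd u$-volume one. The measure induced by $\mu$ on $\cS_\eps$ is $\eps^q\,\dd h\,\dd\nu_\eps$.

For $s,t>0$, apply $\diag(s,t)$ and then reset the heights to $s\eps h^0$. This is a bijection $\Phi_{s,t}:\cR_\eps\to\cR_{s\eps}$. It multiplies $A_0$ by $st$ and the measure by $(st)^n$. Hence
\begin{equation}\label{eq:B}
\nu_\eps(A_0\le t)=B\,t^n\qquad(t>0),
\end{equation}
where $B$ does not depend on $\eps$. If $n=0$, then $B$ is the number of twist tori in $\cR_\eps$.

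\begin{proposition}\label{prop:law}
The number $B$ is finite, and Theorem~\ref{th:main}{\rm(b)} holds. If $n\ge1$, then
\[
c_F(\cM,\cC)=\frac{2nB}{|\Aut\cC|\Vol(\cM_1)}\int_{K\cap\{|a|<1\}}F(a)(1-|a|)^{n-1}\dd a .
\]
\end{proposition}

\begin{proof}
We may assume $F\ge0$. Let $A$ be the area of the surface, and let $a_i$ be the proportion of it taken by $C_i$. Choose $f\ge0$ with $\int f=1$. We compute
\[
I=\int_\cM\ \sum_{\text{type }\cC}F(a)f(\hol\gamma)\,e^{-A}\,\dd\mu
\]
in two ways.

By \eqref{eq:SV} and scaling, the sum has mean $c_F/A$ on the surfaces of area $A$. Since $\mu(A\le t)=t^d\Vol(\cM_1)/2d$, we get
\[
I=\tfrac12\,c_F\Vol(\cM_1)\int_0^\infty A^{d-2}e^{-A}\,\dd A=\tfrac12(d-2)!\,c_F\Vol(\cM_1).
\]

On the other hand, $|\Aut\cC|\,I$ is an integral over the space of pairs formed by a surface and a named configuration. Disintegrate it along $v=\hol\gamma\in\R^2\setminus\{0\}$. The group $SL(2,\R)$ permutes the fibres transitively and preserves their measures, $A$ and $a$. So every fibre gives the same integral as $\cS_1$:
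\[
|\Aut\cC|\,I=\int_{W_+}\int_{\cR_1}F\Big(\frac{w_1h_1}A,\dots,\frac{w_kh_k}A\Big)e^{-A}\,\dd\nu_1\,\dd h,
\qquad A=A_0+\sum w_ih_i .
\]
Taking $F=1$ shows that $B<\infty$.

If $n\ge1$, then by \eqref{eq:B} the variable $A_0$ has distribution $nBA_0^{n-1}\dd A_0$. Substitute $w_ih_i=Aa_i$ and $A_0=A(1-|a|)$, so that $\dd h\,\dd A_0=A^q\,\dd A\,\dd a$. The integral over $A$ equals $(n+q-1)!=(d-2)!$, and the formula follows.

If $n=0$, then $A_0=0$ and $\dd h=A^{q-1}\dd A\,\dd_1a$. The integral over $A$ is again $(d-2)!$, which gives Theorem~\ref{th:main}(b).
\end{proof}

\subsection{The principal boundary}\label{sec:boundary}

Assume $n\ge1$. We identify $B$ by letting $\eps$ tend to $0$ in \eqref{eq:B}.

An \emph{interior} saddle connection is one whose interior avoids $\Theta$. It is never horizontal. We call $S\in\cR_\eps$ \emph{$\delta$-thick} if $A_0\le1/\delta$ and all its interior saddle connections have length at least $\delta$.

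The corners of a boundary circle of $Y$ have angles in $\pi\Z$. They are not all equal to $\pi$, since otherwise the circle would bound a further horizontal cylinder. So in a $\delta$-thick surface with $\eps$ small, $Y$ contains no cylinder of small width, and the edges of its Delaunay triangulation are bounded in terms of $\delta$.

Take a sequence of $\delta$-thick surfaces with $\eps\to0$. After passing to a subsequence, these triangulations have constant combinatorics and converging edges. The triangles with a side on $\partial Y$ flatten, and the others do not. Thus $Y$ converges to a closed, possibly disconnected translation surface $S'$, each boundary circle becoming a marked point. The components of $\Theta$ have diameter $O(\eps)$. Hence $S\to S'$ in the sense of (T3), with space of vanishing cycles $V$.

The \emph{principal boundary} $\cM'$ of $\cC$ is the set of all such limits, for all $\delta>0$. It meets finitely many strata, and it is closed in each of them by a diagonal argument.

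\subsubsection*{Charts}
Fix $S'\in\cM'$ and a triangulation of $S'$ by saddle connections. At a marked point coming from a boundary circle, the horizontal separatrices cut out sectors of angle $\pi$. In $Y$, the horizontal separatrices leaving the corners cut that circle into the same number of straight chains of edges of $G$, some of which may be empty. There are finitely many ways to match the sectors with the chains. Fix such a \emph{matching}.

Each sector contains a non-horizontal edge of the triangulation; choose one. Slit $S'$ along the chosen edges. In each slit insert a trapezoid whose two horizontal sides are the chains assigned to its ends, inserting nothing if both are empty. Now glue along $G$ and add the cylinders, cut along the $s_i$. This gives a cell decomposition of a closed surface.

For small $b>0$, let $U_b$ be the set of $z\in H^1(S,\Sigma;\C)$ such that
\begin{itemize}
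\item $z(e)=\eps\ell_e$ on the edges of $G$, for some $\eps\in(0,b)$;
\item $\operatorname{Im}z(s_i)>0$ for all $i$;
\item on the remaining edges, $z$ differs by less than $b$ from the periods of $S'$.
\end{itemize}
The set $U_b$ is convex. Each of its points defines a translation surface, because the trapezoids have horizontal bases and non-horizontal sides.

Conversely, if $Y$ is close to $S'$, straightening the edges of the triangulation in $Y$ produces such a decomposition. Up to the automorphisms of $S'$, the matching is unique, and $z$ is unique up to Dehn twists in the cylinders.

Let $z_0\in\Ann V\otimes\C$ be the period vector of $S'$. A \emph{sheet} in $U_b$ is the tangent space $T$ of $\cM$ at a point of $U_b$ lying in some $\cS_\eps$. We consider sheets modulo Dehn twists in the cylinders. By convexity, all of $(T\otimes\C)\cap U_b$ lies in $\cM$.

\begin{lemma}\label{lem:sheets}
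For $b$ small there are finitely many sheets in $U_b$, and each of them satisfies $z_0\in T'\otimes\C$.
\end{lemma}

\begin{proof}
Take sheets $T_j$ in $U_{b_j}$ with $b_j\to0$. After deforming the cylinders, they contain surfaces converging to $S'$. By (T3), for large $j$ the spaces $T_j'$ take finitely many values and $z_0\in T_j'\otimes\C$. This proves the second claim.

If the first claim fails, we may take the $T_j$ pairwise distinct, with $T'_j=T'$ constant. Write $T_j=\R\eta_j\oplus W\oplus T'$ as in \eqref{eq:split}. Dehn twists allow us to assume $0\le\eta_j(s_i)<w_i$. We may also take $\eta_j$ orthogonal to $T'$, for a fixed Euclidean norm. Fix one chart $U_b$, and pass to a subsequence so that one of two cases occurs.

\emph{The $\eta_j$ are bounded.} For a small fixed $\eps$, the points $z_0+\eps(\eta_j+ih^0)$ lie in a compact subset of $U_b$. They lie on distinct branches of $\cM$. This is impossible, since $\cM$ is properly immersed.

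\emph{The norms $\|\eta_j\|$ tend to infinity, and $\eta_j/\|\eta_j\|\to\eta_\infty$.} The $\eta_j$ are bounded on $V$, so $\eta_\infty\in\Ann V$. It is a unit vector orthogonal to $T'$. Take $c>0$ small and put $\eps_j=c/\|\eta_j\|$. The surfaces $z_0+\eps_j(\eta_j+ih^0)$ lie in $\cM$ and have tangent spaces $T_j$. They converge to $z_0+c\eta_\infty$, with vanishing cycles $V$. By (T3) this limit lies in $T'\otimes\C$. So does $z_0$, and hence $\eta_\infty\in T'$. This is a contradiction.
\end{proof}

A \emph{smoothing} of $S'$ is a matching together with one of its finitely many sheets.

For a given smoothing, the points of $\cR_\eps$ in the chart have the form \eqref{eq:coord}, with $u\in W/\Lambda$ and $z'\in T'\otimes\C$ near $z_0$. Conversely, almost every point of this form lies in $\cR_\eps$. Indeed, almost every $z'$ has no horizontal saddle connection, since no saddle connection of $z'$ can vanish identically on $T'$. Collapsing the trapezoids maps $Y$ onto the surface $z'$ and preserves the horizontal leaves. So the point \eqref{eq:coord} has no horizontal saddle connection outside $G$, and its type is exactly $\cC$.

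Each twist torus has volume one. Therefore, near $S'$, the measures $\nu_\eps$ converge as $\eps\to0$ to
\[
\nu'=\sum_{\text{smoothings}}\dd z'\big|_{T'\otimes\C},
\]
and $\cM'$ is the union of these subspaces $T'\otimes\C$. By (T3) they are branches of an algebraic variety. As $\cM'$ is closed, it is a finite union of irreducible components $\cM'_j$ of such varieties, all of dimension $n$.

The measure $\nu'$ is globally defined, and it is locally a Lebesgue measure on each $\cM'_j$. Choose any flat volume element on $\cM'_j$, with associated measure $\mu_j$. At a generic point of $\cM_j'$, put
\begin{equation}\label{eq:M}
M_j=\frac1{|\Aut\cC|}\sum_{\text{smoothings}}\frac{\dd z'}{\dd\mu_j}.
\end{equation}
This number is locally constant, hence constant, and $\nu'=|\Aut\cC|\sum_jM_j\mu_j$.

It remains to check that no mass is lost in the limit.

\begin{lemma}\label{lem:tight}
Let $D\subset\cR_\eps$ be the set of surfaces with $A_0\le1$ and an interior saddle connection shorter than $\delta$. Then $\nu_\eps(D)=O(\delta^2)$, uniformly for small $\eps$.
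\end{lemma}

\begin{proof}
Fix a compact set $Q\subset W_+$ of positive volume. Given $S\in D$, $s\in[1,2]$ and $h\in Q$, apply $\Phi_{s,1/s}$, stretch the cylinders to the heights $h/(s\eps)$, and rotate by any angle. In the space of pairs of a surface and a named configuration, the resulting set has measure
\[
2\pi\int_\eps^{2\eps}t\cdot t^q\Vol(Q/t)\,\nu_\eps(D)\,\dd t=3\pi\eps^2\Vol(Q)\,\nu_\eps(D).
\]

The cylinders so obtained have width $O(\eps)$ and area bounded below. For small $\eps$, two such cylinders on one surface are equal or disjoint, since their heights exceed their widths. So each surface of $\cM$ is obtained a bounded number of times.

These surfaces have area in a fixed compact interval of $(0,\infty)$. They carry two non-parallel saddle connections, of lengths $O(\eps)$ and at most $2\delta$. By (T4) they form a set of measure $O(\eps^2\delta^2)$. Comparing the two estimates proves the lemma.
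\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
For fixed $\delta$ and small $\eps$, finitely many charts cover the $\delta$-thick part of $\cR_\eps$. In these charts $A_0=\area(z')+O(\eps)$. Let $\eps\to0$ and then $\delta\to0$. Equation \eqref{eq:B} and Lemma~\ref{lem:tight} give $B=\nu'(\area\le1)$, that is,
\[
2nB=|\Aut\cC|\sum_jM_j\Vol(\cM'_{j,1}).
\]
In particular the volumes are finite. Now apply Proposition~\ref{prop:law}.
\end{proof}

\subsection{Mean area of a cylinder and of the periodic region}

\begin{proof}[Proof of Corollaries~\ref{cor:p} and~\ref{cor:beta}]
Put $t=|a|$. For $n\ge1$, the measure in Theorem~\ref{th:main} is
\[
t^{q-1}(1-t)^{n-1}\,\dd t\ \dd_1a .
\]
This product form gives Corollary~\ref{cor:beta}. It also shows that, for $F$ homogeneous of degree $p$,
\[
\int_{K\cap\{|a|<1\}}F(a)(1-|a|)^{n-1}\dd a=\frac{(n-1)!}{\Gamma(n+q+p)}\int_KF(a)e^{-|a|}\dd a .
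\]
The cylinder $C_i$ has width at most $L$ exactly when the configuration has length at most $L/w_i$. So $c_{\area^p}=c_F$ with $F=\sum_iw_i^{-2}a_i^p$, which gives Corollary~\ref{cor:p}.

For $n=0$, use instead $\int_KFe^{-|a|}\dd a=\Gamma(q+p)\int_{K\cap\{|a|=1\}}F\,\dd_1a$.
\end{proof}

\subsection{Individual surfaces}

\begin{proof}[Proof of Corollary~\ref{cor:every}]
We follow the counting argument of \cite{EMa}, and may assume $\varphi\ge0$. By Lemma~\ref{lem:regular} and \eqref{eq:SV}, the right hand side is the Siegel--Veech constant $c$ of $N_\varphi$.

For $f\in C_c(\R^2)$ let $\hat f=\sum_C\varphi(\area C)f(\hol C)$. Consider a smooth point of the orbit closure where parallel saddle connections are proportional on $T$. Near such a point, the saddle connections of bounded length do not change, and neither does their relation of parallelism. So the cylinders of bounded width do not change either. Hence $\hat f$ is continuous almost everywhere. By (T5) it is uniformly integrable on the circles $\{g_tr_\vartheta S\}_\vartheta$, and its averages over them tend to $c\int f$ for $t\notin Z$.

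Given $\chi\in C_c(0,\infty)$, take $f(x,y)=\beta(x)\,y\,\chi(y)$ with $\beta\in C_c(\R)$ and $\int\beta=2\pi$. The average of $f(g_tr_\vartheta v)$ over $\vartheta$ is $e^{-2t}(\chi(e^{-t}|v|)+o(1))$, uniformly in $v$. It vanishes unless $|v|=O(e^t)$. Since $N_1(S,L)=O(L^2)$, we get
\[
e^{-2t}\sum_C\varphi(\area C)\,\chi(e^{-t}|\hol C|)\longrightarrow2\pi c\int_0^\infty\chi(y)\,y\,\dd y\qquad(t\notin Z).
\]
Approximate the indicator function of $[\kappa,1]$ from above and below, and let $\kappa\to0$. The cylinders of width below $\kappa e^t$ contribute only $O(\kappa^2)$.
\end{proof}

\section{Extremal properties of configurations}\label{sec:extremal}

\subsection{Maximal mean area of the periodic region}

\begin{proof}[Proof of Theorem~\ref{th:max}]
The mean is $q/(d-1)$ by Corollary~\ref{cor:beta}. By (T1), the image of $W$ in absolute cohomology has dimension one. The kernel has dimension at most $r$, so $q\le r+1$. For $r=0$ this is always an equality.

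For $r\ge1$, start from a component of $\cH(2\rk-2)$ (tori with one marked point if $\rk=1$) and add $r$ free marked points. On an open set these points lie at different heights inside one cylinder. They cut it into $r+1$ cylinders with independent heights. Now take the maximal abelian cover of exponent two of the punctured surface. It is ramified above every marked point, as there are at least two of them. These covers form an orbit closure of rank $\rk$ and REL $r$, and the lifted configuration has $q=r+1$.
\end{proof}

\subsection{Cylinders of large area}

\begin{proof}[Proof of Theorem~\ref{th:converse}]
Let $\mathbb P_\cC$ be the law of $a$ given by Theorem~\ref{th:main}. Then
\[
c_{\cyl,A\ge x}(\cM)=\sum_\cC\sum_iw_i^{-2}\,c_{\conf}(\cM,\cC)\,\mathbb P_\cC(a_i\ge x).
\]
Let $e_i$ be the $i$-th basis vector of $\R^k$.

If $C_i$ is free, then $e_i\in W$. So $K$ is the product of the ray through $e_i$ and a cone of dimension $q-1$. Integrating over that cone shows that $a_i$ has density proportional to $(1-a_i)^{d-3}$ when $d\ge3$, and $a_i=1$ when $d=2$. In both cases $\mathbb P_\cC(a_i\ge x)=(1-x)^{d-2}$.

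If $C_i$ is not free, then $e_i\notin\overline K$. So the maximum of $a_i$ on the compact set $\overline K\cap\{|a|\le1\}$ is less than $1$. By (T1) only finitely many cones $K$ occur. Let $x_0<1$ be the largest of these maxima, or $0$ if there is none. For $x>x_0$ only the free cylinders contribute, which proves the formula.

In a stratum every cylinder is free. Conversely, suppose $\cM$ is not a component of a stratum. By (T2) some surface of $\cM$ has a cylinder that is not free. This cylinder persists on an open set and stays non-free there, since $\gamma_i^*\notin T$ is preserved by parallel transport. By \eqref{eq:SV}, $\theta(\cM)<1$.
\end{proof}

\section{A counterexample to the intersection formula}\label{sec:counter}

Let $\mathcal E$ be an elliptic curve with flat coordinate $\zeta$, let $P\in\mathcal E$ have order three, and let $v\in\mathcal E$ satisfy $2v\notin\{0,-P,-2P\}$. Consider
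\[
X:\quad y^2=\big(\wp(\zeta)-\wp(v)\big)\big(\wp(\zeta)-\wp(v+P)\big),\qquad\omega=\dd\zeta .
\]
This is a double cover of $\mathcal E$ branched at $\pm v$ and $\pm(v+P)$, so $(X,\omega)\in\cH(1,1,1,1)$. The cover is determined by topological data, and its periods are linear in $v$ and the lattice of $\mathcal E$. These surfaces therefore form an orbit closure $\cM$ with $\rk=r=1$.

\begin{proof}[Proof of Theorem~\ref{th:counter}]
The involution $(\zeta,y)\mapsto(-\zeta,y)$ has a conic as its quotient, so it is hyperelliptic. It fixes no zero of $\omega$. By (T6) the Lyapunov exponents of $\cM$ sum to $2$, and
\[
c_{\area}(\cM)=\frac3{\pi^2}\Big(2-\frac12\Big)=\frac9{2\pi^2}.
\]

We compute the right hand side of \eqref{eq:conj} on the universal elliptic curve over the modular curve $X(6)$, whose points are the pairs $(\mathcal E,v)$. After a generically finite base change it maps onto $\mathbb P\overline\cM$, by taking admissible double covers. Such base changes multiply the numerator and the denominator by the same degree, so we leave them out of the notation.

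Let $\lambda$ be the Hodge class of $\mathcal E$, of degree $l>0$ on $X(6)$. Since $\omega=\dd\zeta$, we have $\xi=-\lambda$. The right hand side of \eqref{eq:conj} is thus
\[
\frac{\psi\cdot\delta}{4\pi^2\,\psi\cdot\lambda},
\]
where $\psi$ is the cotangent class at the chosen zero.

The branch points collide along the three divisors
\[
Z_j=\{2v=-jP\},\qquad j=0,1,2 .
\]
Each consists of four sections of $6$-torsion points, so $Z_j\cdot\lambda=4l$. Over the cusps these sections pass through distinct smooth points of the hexagonal fibres, and no other collisions occur.

On $\overline{\cM}_{1,4}$, the cotangent class at a marked point is $\lambda$ plus the boundary divisors where that point lies on a rational tail. At a ramification point of the double cover, $\psi$ is half of this class. Hence
\[
2\psi=\begin{cases}\lambda+Z_0+Z_1&\text{at the zeros above }\pm v,\\
\lambda+Z_2+Z_1&\text{at the zeros above }\pm(v+P).\end{cases}
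\]
As $\lambda^2=0$, we get $\psi\cdot\lambda=4l$ in both cases.

Let $\delta_{\hor}$ be the part of $\delta$ given by the horizontal nodes, where $\omega$ has simple poles. It lies over the cusps, so $\lambda\cdot\delta_{\hor}=0$. Its degree on $Z_j$ counts the degenerations of the components of the limit curve on which $\omega\ne0$.
\begin{itemize}
\item On $Z_1$ we have $\wp(v+P)=\wp(v)$, and these components are two copies of $\mathcal E$. Each contributes $12\lambda$, so $Z_1\cdot\delta_{\hor}=24\cdot4l$.
\item On $Z_0$ and $Z_2$ there is one such component, a double cover of $\mathcal E$ branched at two torsion points. It sweeps out Teichm\"uller curves in $\cH(1,1)$. By (T6), $Z_0\cdot\delta_{\hor}=Z_2\cdot\delta_{\hor}=15\cdot4l$.
\end{itemize}
So $\psi\cdot\delta_{\hor}=\frac12(24+15)\cdot4l$ for each of the four zeros.

Finally, $\delta-\delta_{\hor}$ is effective and $\psi$ is nef. Therefore
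\[
\frac{\psi\cdot\delta}{4\pi^2\,\psi\cdot\lambda}\ge\frac{39}{8\pi^2}>\frac{9}{2\pi^2}.\qedhere
\]
\end{proof}

\begin{remark}
The last step works for any weighting of the non-horizontal boundary by non-negative coefficients, including zero. So the conclusion does not depend on the convention for $\delta$.

The true value is $4\pi^2c_{\area}=18=(15+24+15)/3$, the average over the three kinds of collision. Each $\psi$-class sees only two of them.
\end{remark}

\section{Toolbox}\label{sec:toolbox}

We collect the quoted results. Parallel cylinders are \emph{$\cM$-parallel} if their core curves are proportional on $T$.

\smallskip\noindent\textbf{(T1) Cylinder deformations.}
Consider a full class of $\cM$-parallel cylinders.
\begin{itemize}
\item Its vector of heights lies in $W$ \cite{Wr}.
\item Every element of $W$ is a multiple of this vector, up to a class that vanishes on absolute homology \cite[Theorem 1.5]{MW1}.
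\item The space $W$ is rational in the coordinates $u_i/w_i$, so $\Lambda$ is a lattice in $W$ \cite[Lemma 4.6]{MW1}.
\item For given $\cM$, only finitely many pairs $(w,W)$ occur (\cite[Theorem 5.1]{MW1}, \cite[Theorem 5.3]{CW}).
\end{itemize}

\smallskip\noindent\textbf{(T2) Free cylinders} \cite[Theorem 1.5]{MW2}.
If every cylinder on every surface of $\cM$ is free, then $\cM$ is a connected component of a stratum.

\smallskip\noindent\textbf{(T3) The boundary} (\cite[Theorem 1.2]{CW}; see \cite{MW1} for connected limits).
Consider the partial compactification of \cite{MW1}, in which the parts of a surface that collapse are discarded. The boundary of $\cM$ meets each stratum of possibly disconnected surfaces in an algebraic variety. This variety is locally a finite union of linear subspaces in period coordinates.

Suppose that $S_j\in\cM$ converge to $S'$, with tangent spaces $T_j$ and vanishing cycles $V$. For large $j$, the space $\Ann V$ is identified with the relative cohomology of $S'$. The spaces $T_j\cap\Ann V$ then take finitely many values, each the tangent space of a branch of the boundary at $S'$. In particular their complexifications contain the period vector of $S'$.

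(If $S_j$ is a self-crossing point, the statement applies to any chosen branch, after moving $S_j$ slightly along that branch.)

\smallskip\noindent\textbf{(T4) Short saddle connections} \cite[Theorem 1.1]{Do}.
The surfaces of $\cM_1$ having non-parallel saddle connections of lengths less than $\eps_1$ and $\eps_2$ form a set of measure $O(\eps_1^2\eps_2^2)$.

\smallskip\noindent\textbf{(T5) Circle averages.}
Let $g_t=\diag(e^t,e^{-t})$, let $r_\vartheta$ be the rotations, and let $S$ have area one and orbit closure $\cM$. The uniform measures on the circles $\{g_tr_\vartheta S\}_\vartheta$ converge to the invariant probability measure of $\cM_1$ as $t\to\infty$ outside a set of density zero. This is \cite[Corollary 1.3]{Fo}, based on \cite{EMM}.

Let $\ell$ be the length of the shortest saddle connection, and let $1<s<2$. The number of saddle connections of bounded length is $O(\ell^{-s})$, and the circle averages of $\ell^{-s}$ are bounded in $t$. The number of saddle connections of length at most $L$ on $S$ is $O(L^2)$. For these three facts see \cite[\S5]{EMa}.

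\smallskip\noindent\textbf{(T6) Lyapunov exponents.}
With unoriented cylinders, the sum of the non-negative Lyapunov exponents of $\cM$ equals
\[
\frac1{12}\sum_i\frac{d_i(d_i+2)}{d_i+1}+\frac{\pi^2}3c_{\area}(\cM).
\]
Suppose the surfaces of $\cM$ are hyperelliptic of genus $g$, with no zero at a Weierstrass point. Then this sum is $(g+1)/2$. These are Theorems 1 and 3 of \cite{EKZ}, whose regularity hypothesis always holds by \cite{AMY}.

On a Teichm\"uller curve one has $\deg\delta=-4\pi^2c_{\area}\deg\xi$, which is the one-dimensional case of \cite[Theorem 1.1]{CGM}. In $\cH(1,1)$ the exponents sum to $3/2$, so $\deg\delta=-15\deg\xi$.

\end{document}
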